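\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Nodd}{\mathbb{N}_{\mathrm{odd}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
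\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Breathers in periodic media of any dimension]{Breathers for semilinear wave equations in periodic media of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35L71, 35B10; Secondary: 35A15, 35P05}
\keywords{Semilinear wave equation, breathers, periodic media, spectral gaps, dual variational method}

\begin{abstract}
We prove that in every dimension $N$ there are $\Z^N$-periodic coefficients $V$ for which $V(x)\partial_t^2u-\Delta u+mu=\Gamma(x)|u|^{p-1}u$ has real-valued, time-periodic and exponentially localized solutions, called breathers. Such media were previously known for $N=1$. Our coefficients are H\"older continuous, and they are dense among the positive continuous periodic functions. The result covers every energy-subcritical exponent, and every $p>1$ for almost every mass $m$. In particular, we obtain classical breathers of the cubic wave equation in dimensions two and three. For $p<\frac{N+1}{N-1}$, all frequencies outside a set of finite measure occur. The proof rests on the construction of media with a very sparse spectrum, for which the inverse of the wave operator has an integrable kernel.
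\end{abstract}

\maketitle

\section{Introduction and main result}

We look for breathers of the semilinear wave equation
\begin{equation}\label{eq:main}
V(x)\partial_t^2u-\Delta u+mu=\Gamma(x)|u|^{p-1}u,\qquad (x,t)\in\R^N\times\R,
\end{equation}
where $m\ge0$, $p>1$, and $V>0$ and $\Gamma$ are $\Z^N$-periodic. A breather is a real-valued solution which is periodic in time and localized in space. If its frequency is $\omega$, the nonlinearity excites all odd harmonics $k\omega$, and a harmonic that can propagate is expected to carry energy to infinity. Accordingly, the classical breathers of the sine-Gordon equation do not survive general perturbations of the nonlinearity \cite{BMW,Denzler}.

For $N=1$, Blank, Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS} removed this obstruction by means of a periodic step function whose spectral gaps contain all the relevant harmonics. Variational constructions followed, by Hirsch and Reichel \cite{HR} on the line and by Maier, Reichel and Schneider \cite{MRS} on a periodic graph. Henninger, Ohrem and Reichel \cite{HOR} treat all $p>1$ and perturbed periodic media. In all of these works the medium is one-dimensional and $\omega$ is tuned to it. For $N\ge2$, Scheider \cite{Scheider} and Mandel and Scheider \cite{MS} found breathers in homogeneous media, but these are only weakly localized. Plum and Reichel \cite{PR} found breathers of a radially symmetric curl-curl equation among gradient fields, for which the equation becomes an ODE.

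To our knowledge it has been open whether \eqref{eq:main} has a breather of finite energy for any periodic medium in dimension $N\ge2$. The difficulty is the Bethe--Sommerfeld phenomenon: in higher dimensions one expects only finitely many gaps. This was proved by Parnovski \cite{Parnovski} for Schr\"odinger operators with smooth potentials, and by Vorobets \cite{Vorobets} for smooth separable $V$ in the plane. Recently Ammari, Gao and Qiu \cite{AGQ} used thin layers to construct planar divergence-form operators with rough coefficients and infinitely many gaps. For breathers much more is needed, namely a gap at \emph{every} odd harmonic, with widths that grow fast enough to control the nonlinearity. We show that such media exist in every dimension, and that they approximate every continuous periodic medium.

Our starting point is the construction of rogue waves by Henninger \cite{H}. There the wave operator is expanded with respect to a spatial operator with eigenvalues $\nu_n$, and a coefficient depending on $t$ is chosen so that each $\nu_n$ lies well inside an instability zone of the remaining ODE. We use this idea twice. First we apply it in thin slabs, with a space variable in the role of $t$. The transversal operator now has continuous spectrum, so we replace the periodic coefficient by one with slowly varying period, as in the chirped mirrors of optics. Every transversal spectral value then meets an instability zone somewhere in the slab. Such slabs cut space into small boxes of few different types, and the spectrum collapses onto a sparse sequence $\nu_n$. Secondly, we keep the numbers $\sqrt{\nu_n}$ away from the temporal frequencies, as in assumption (A7) of \cite{H}. Because the sequence is sparse, most $\omega$ satisfy a sufficient form of this condition.

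Several related ideas are known. Castro and Zuazua \cite{CZ} trapped waves by resonant oscillations of a H\"older coefficient on a sequence of scales. Avila \cite{Avila} obtained exponentially thin bands by juxtaposing blocks with different gaps, and Damanik, Fillman and Gorodetski \cite{DFG} carried thin spectra to higher dimensions. Bockelman and Strichartz \cite{BS} observed that the sparse spectra of fractals make certain operators of wave type invertible.

We write $a\lesssim b$ if $a\le Cb$ with a constant $C$ that depends only on the equation and on fixed exponents, and $a\approx b$ if $a\lesssim b\lesssim a$. The norm of $L^r$ is $\|\cdot\|_r$, the conjugate exponent is $r'$, and all cubes are parallel to the axes. For $\lambda\in\R$ let
\[
H_\lambda\coloneqq-\Delta+m-\lambda V\colon H^2(\R^N)\subset L^2(\R^N)\to L^2(\R^N).
\]
We denote by $\sigma_m$ the spectrum of $\frac1V(-\Delta+m)$ in $L^2(\R^N,V\dd x)$, which is the set of $\lambda$ for which $H_\lambda$ is not invertible. We fix $0<\alpha<\frac1{3(N+6)}$, put $\vartheta\coloneqq(N+6)\alpha<\frac13$, and make the following assumptions.
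\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $V,\Gamma\in L^\infty(\R^N)$ are $\Z^N$-periodic, $\essinf V>0$, and either $\essinf\Gamma>0$ or $\esssup\Gamma<0$.
\item\label{A2} There are functions $\nu_n\colon[0,\infty)\to[1,\infty)$, $n\in\N$, such that $n\lesssim\nu_n(0)^{\alpha/2}$ and $\nu_n(m')-\nu_n(m)\approx m'-m$, uniformly in $n$ and in $0\le m<m'$.
\item\label{A3} Let $m\ge0$ and $b>0$. For every sufficiently large $\lambda\in\sigma_m$ there are $n\in\N$ and a real $\varphi\in H^2(\R^N)$, supported in a unit cube, such that
\[
|\lambda-\nu_n(m)|\le\lambda^{-b},\qquad\|\varphi\|_2=1,\qquad\|H_\lambda\varphi\|_2\le\lambda^{-b}.
\]
\item\label{A4} Let $m\ge0$ and $b>0$. If $\lambda$ is sufficiently large and $D\coloneqq\dist(\lambda,\sigma_m)\ge\lambda^{-b}$, then for all cubes $Q,Q'$
\[
\|\one_QH_\lambda^{-1}\one_{Q'}\|_{L^2\to L^2}\lesssim D^{-1}\exp\bigl(-\lambda^{(1-\alpha)/2}\dist(Q,Q')\bigr).
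\]
\end{enumerate}

Our main result consists of the next theorem together with Theorem~\ref{thm:media}, which provides the media.

\begin{theorem}\label{thm:main}
Assume \ref{A1}--\ref{A4}, and let $m\ge0$ and $p>1$.
\begin{enumerate}
\item If $N\frac{p-1}{p+1}<1-\vartheta$, then \eqref{eq:main} has a breather in the sense of Definition~\ref{def:breather} for every frequency $\omega>0$ outside a set of finite Lebesgue measure.
\item If $N\frac{p-1}{p+1}<2-\vartheta$, then every half-line $(R,\infty)$ contains a set of positive measure of frequencies for which \eqref{eq:main} has a breather.
\item There is a null set $Z\subset[0,\infty)$, depending only on $V$, such that for $m\notin Z$ the conclusion of \textup{(b)} holds for every $p>1$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:breather}
A \emph{breather} of frequency $\omega$ is a real-valued distributional solution $u\ne0$ in $C(\R;H^1(\R^N))\cap C^1(\R;L^2(\R^N))$ such that, for some $C>0$,
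\[
u(x,t+\tfrac\pi\omega)=-u(x,t)\quad\text{and}\quad|u(x,t)|\le C\ee^{-|x|}\quad\text{almost everywhere.}
\]
\end{definition}

\begin{remark}
\begin{enumerate}
\item We can take $\alpha$ arbitrarily small. Hence part (a) reaches every $p$ with $(N-1)p<N+1$, and part (b) reaches every $p$ with $(N-2)p<N+2$.
\item Part (a) seems to be new even for $N=1$, since the frequency need not be tuned to the medium.
\end{enumerate}
\end{remark}

\subsection{Examples for $V$}

\begin{theorem}\label{thm:media}
Let $N\ge1$ and $\eps>0$, let $\alpha$ be as above, and let $V_*$ be positive, continuous and $\Z^N$-periodic. Then there is a positive, H\"older continuous, $\Z^N$-periodic function $V$ with $\|V-V_*\|_\infty\le\eps$ which satisfies \ref{A2}--\ref{A4}.
\end{theorem}

The function $V$ is given explicitly in \eqref{eq:V}. It oscillates on infinitely many scales and its H\"older exponent is small. We do not know whether \eqref{eq:main} can have breathers for smooth periodic $V$ when $N\ge2$.

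\subsection{Examples for the nonlinearity}
Let $V$ be any of the functions from Theorem~\ref{thm:media}.

\begin{example}[Cubic wave equation]
Let $N\le3$. By Theorem~\ref{thm:main}(b), the equation $V(x)\partial_t^2u-\Delta u=\pm u^3$ has breathers for either sign.
\end{example}

\begin{example}[Sine-Gordon equation]\label{ex:sg}
Let $N\le3$. The conclusion of Theorem~\ref{thm:main}(b) also holds for $V(x)\partial_t^2u-\Delta u+\sin u=0$.
\end{example}

For the cubic equation the breathers are classical solutions.

\begin{theorem}\label{thm:reg}
If $V$ and $\Gamma$ are H\"older continuous and $p$ is an odd integer, then the breathers constructed in Theorem~\ref{thm:main} belong to $C^2(\R^N\times\R)$.
\end{theorem}

In Section~\ref{sec:setting} we state kernel estimates for the inverse of the wave operator and introduce a dual functional. In Section~\ref{sec:proof} we find a critical point, show that it gives a breather, and prove Theorems~\ref{thm:main} and~\ref{thm:reg} and Example~\ref{ex:sg}. Appendix~\ref{sec:media} contains the proof of Theorem~\ref{thm:media} and can be read independently. The kernel estimates are proved in Appendix~\ref{sec:kernel}. Outside Appendix~\ref{sec:media}, assumptions \ref{A1}--\ref{A4} are always in force.

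\section{Variational setting and kernel estimates}\label{sec:setting}

We rescale time so that the period is $2\pi$ and work on $\Omega\coloneqq\R^N\times\T$, where $\T=\R/2\pi\Z$ is given total measure one. The wave operator becomes $\omega^2V\partial_t^2-\Delta+m$. On the $k$-th term of $u=\sum_k\hat u_k(x)\ee^{\ii kt}$ it acts as $H_{k^2\omega^2}$. For a function $\cK$ on $\R^N$ and $r\in[1,\infty]$ we put
\[
[\cK]_r\coloneqq\|\ee^{|\cdot|}\cK\|_{r'}.
\]

\begin{definition}\label{def:adm}
A frequency $\omega>0$ is \emph{admissible} if for each $k\in\Nodd$ the operator $H_{k^2\omega^2}$ is invertible, its inverse has an integral kernel $R_k$ with $|R_k(x,y)|\le\cK_k(x-y)$, and
\begin{equation}\label{eq:adm}
\sum_{k\in\Nodd}k^s[\cK_k]_r<\infty\qquad\text{whenever } s\ge0 \text{ and } s+\tfrac Nr\le1-\vartheta.
\end{equation}
In this case we write $\cK\coloneqq2\sum_{k\in\Nodd}\cK_k$.
\end{definition}

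The following two theorems contain all that we need from the linear theory.

\begin{theorem}\label{thm:adm}
Let $m\ge0$. All $\omega>0$ outside a set of finite measure are admissible.
\end{theorem}

The second one concerns frequencies very close to the spectrum, where we will find small breathers.

\begin{theorem}\label{thm:near}
There is a null set $Z\subset[0,\infty)$ with the following property. For every $m\ge0$ and $B\ge2$ there are arbitrarily large $\omega_*$ such that, with $\rho\coloneqq\omega_*^{-B}$, the following holds.
\begin{enumerate}
\item There is a real $\varphi\in H^2(\R^N)$, supported in a unit cube, with $\|\varphi\|_2=1$ and $\|H_{\omega_*^2}\varphi\|_2\le\rho$.
\item Each of the two intervals $\omega_*\pm[\rho,2\rho]$ contains a set of measure at least $\rho/2$ of admissible frequencies for which $\cK\le\cK^0+\rho^{-1}\cK^1$, where
\[
[\cK^0]_r\lesssim\omega_*^{3N+4}\ \text{ if }\tfrac Nr\le1-\vartheta,\qquad
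[\cK^1]_r\lesssim\omega_*^{3N+4}\ \text{ if }\tfrac Nr\le2-\vartheta.
\]
If $m\notin Z$, the bound for $\cK^1$ holds for all $r\in[1,\infty]$.
\end{enumerate}
\end{theorem}

Both are proved in Appendix~\ref{sec:kernel}. Large exponents will be handled by truncation, so we consider the more general equation
\begin{equation}\label{eq:f}
\omega^2V\partial_t^2u-\Delta u+mu=\Gamma f(u)\qquad\text{on }\Omega
\end{equation}
under the following assumption.
\begin{enumerate}[label=(F)]
\item\label{F} The function $f$ is odd and locally Lipschitz. For some $p_0\in(1,p]$ with $N\frac{p_0-1}{p_0+1}<1-\vartheta$, the quotient $f(s)/s^{p_0}$ is nondecreasing on $(0,\infty)$, and $f(s)\approx\min\{s^p,s^{p_0}\}$ there.
\end{enumerate}
We abbreviate
\[
q\coloneqq\tfrac{p+1}{p},\qquad q_0\coloneqq\tfrac{p_0+1}{p_0},\qquad r_0\coloneqq\tfrac{p_0+1}{p_0-1},
\]
so that $1<q\le q_0<2$ and $N/r_0<1-\vartheta$.

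Let $\omega$ be admissible. We invert the wave operator on the odd harmonics by
\[
\cR w(x,t)\coloneqq\int_\Omega2\sum_{k\in\Nodd}R_k(x,y)\cos(k(t-s))\,w(y,s)\dd(y,s).
\]
The kernel of $\cR$ is real and symmetric, and $\cR$ commutes with translations by $\Z^N$. Moreover,
\begin{equation}\label{eq:dom}
|\cR w(x,t)|\le(\cK*\langle w\rangle)(x),\qquad\text{where }\langle w\rangle(y)\coloneqq\int_\T|w(y,s)|\dd s.
\end{equation}
Since $\cK\in L^{r_0'}$ and $r_0'=\frac{p_0+1}2$, Young's inequality shows that $\cR\colon L^{q_0}(\Omega)\to L^{p_0+1}(\Omega)$ is bounded.

We use the dual variational method, as in \cite{BCN,EW,MS}, with the unknown $v=f(u)$. Let $g\coloneqq f^{-1}$ and $G(s)\coloneqq\int_0^sg$. By \ref{F}, the function $g$ is increasing and $g(s)/s^{1/p_0}$ is nonincreasing on $(0,\infty)$. Hence
\begin{equation}\label{eq:G}
\tfrac1{q_0}sg(s)\le G(s)\le sg(s)\approx|s|^q+|s|^{q_0}.
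\end{equation}
On $X\coloneqq L^q(\Omega)\cap L^{q_0}(\Omega)$, with the sum of the two norms, we define $J\coloneqq J_0-\frac12J_1$, where
\[
J_0(v)\coloneqq\int_\Omega|\Gamma|G(v)\dd(x,t),\qquad J_1(v)\coloneqq\int_\Omega|\Gamma|\,v\,\cR(\Gamma v)\dd(x,t).
\]
By \eqref{eq:G} we have $J\in C^1(X)$, and since $\Gamma$ has a fixed sign,
\[
J'(v)=|\Gamma|\bigl(g(v)-\cR(\Gamma v)\bigr)\in X'=L^{p+1}(\Omega)+L^{p_0+1}(\Omega).
\]
Our test functions are built from real, compactly supported $\varphi\in H^2(\R^N)$. For $k\in\Nodd$, the function
\begin{equation}\label{eq:test}
v_{\varphi,k}\coloneqq\Gamma^{-1}(H_{k^2\omega^2}\varphi)\cos(kt)\quad\text{satisfies}\quad J_1(v_{\varphi,k})=\tfrac12\sgn(\Gamma)\int_{\R^N}\varphi\,H_{k^2\omega^2}\varphi\dd x.
\end{equation}

\section{Proof of main result}\label{sec:proof}

In the first two subsections $f$ satisfies \ref{F} and $\omega$ is a fixed admissible frequency, on which constants may depend.

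\subsection{Existence of a critical point}

\begin{lemma}\label{lem:comp}
Let $(w_j)$ be bounded in $L^{q_0}(\Omega)$.
\begin{enumerate}
\item If $w_j\rightharpoonup w$, then $\cR w_j\to\cR w$ in $L^{p_0+1}_{\mathrm{loc}}(\Omega)$.
\item If $\liminf_j|\int_\Omega w_j\cR w_j|>0$, then there are $M>0$ and $x_j\in\Z^N$ such that $\liminf_j\int_{B_M(x_j)\times\T}|w_j|>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\cR_M$ by restricting the kernel of $\cR$ to the set where $|x-y|\le M$ and $\cK(x-y)\le M$. By Young's inequality and dominated convergence, $\cR_M\to\cR$ in the operator norm from $L^{q_0}$ to $L^{p_0+1}$. So it suffices to prove both claims for $\cR_M$.

If $w_j\rightharpoonup w$, then $\cR_Mw_j\to\cR_Mw$ boundedly and almost everywhere, which gives (a). For (b) let $z_j\coloneqq\one_{B_M(0)}*\langle w_j\rangle$. This sequence is bounded in $L^{q_0}$, and
\[
\Bigl|\int_\Omega w_j\cR_Mw_j\Bigr|\le M\|w_j\|_{q_0}\|z_j\|_{p_0+1}\le M\|w_j\|_{q_0}\|z_j\|_{q_0}^{1/p_0}\|z_j\|_\infty^{1-1/p_0}.
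\]
Hence $\liminf_j\|z_j\|_\infty>0$. After increasing $M$ by $\sqrt N$ we can take the centers of the balls in $\Z^N$.
\end{proof}

\begin{theorem}\label{thm:crit}
Let $v_0\in X$ with $J_1(v_0)>0$. Then there is $u\in L^{p_0+1}(\Omega)\setminus\{0\}$ with $f(u)\in X$, $u=\cR(\Gamma f(u))$ and
\begin{equation}\label{eq:level}
\Bigl(\frac1{q_0}-\frac12\Bigr)\int_\Omega|\Gamma|\,uf(u)\dd(x,t)\le\sup_{s\ge0}J(sv_0).
\end{equation}
\end{theorem}

\begin{proof}
For $\|v\|_X\le1$ we have $J_0(v)\gtrsim\|v\|_X^{q_0}$ and $|J_1(v)|\lesssim\|v\|_X^2$. So $J(0)=0$, $J$ has a positive infimum on a small sphere, and $J(sv_0)\to-\infty$ as $s\to\infty$. For a $C^1$ functional with these three properties, the mountain pass theorem without compactness \cite[Chapter 2]{Willem} gives a sequence $(v_j)$ with
\[
J(v_j)\to c,\qquad J'(v_j)\to0,\qquad 0<c\le\sup_{s\ge0}J(sv_0).
\]
By \eqref{eq:G},
\begin{equation}\label{eq:AR}
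\Bigl(\frac1{q_0}-\frac12\Bigr)\int_\Omega|\Gamma|v_jg(v_j)\le J(v_j)-\frac12J'(v_j)[v_j]\le\frac12\int_\Omega|\Gamma|v_jg(v_j).
\end{equation}
The first inequality shows that $(v_j)$ is bounded in $X$. The second then gives
\[
J_1(v_j)=\int_\Omega|\Gamma|v_jg(v_j)+o(1)\ge2c+o(1).
\]
We apply Lemma~\ref{lem:comp}(b) to $\Gamma v_j$. Since $J$ is invariant under $\Z^N$, we may assume $x_j=0$.

Pass to a subsequence with $v_j\rightharpoonup v$ in $X$, and put $u\coloneqq\cR(\Gamma v)$. From $J'(v_j)\to0$ and Lemma~\ref{lem:comp}(a) we get $g(v_j)\to u$ in $L^{p_0+1}_{\mathrm{loc}}$. Along a further subsequence, $v_j\to f(u)$ almost everywhere. As $(v_j)$ is bounded in $L^{q_0}$, the convergence also holds in $L^1_{\mathrm{loc}}$. Therefore $v=f(u)$ and $v\ne0$. Finally, \eqref{eq:level} follows from \eqref{eq:AR} and Fatou's lemma.
\end{proof}

\subsection{Regularity and decay}

\begin{lemma}\label{lem:decay}
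The function $u$ from Theorem~\ref{thm:crit} is a breather of \eqref{eq:f} of frequency one.
\end{lemma}

\begin{proof}
\emph{Step 1: boundedness.} Let $U(x)\coloneqq\esssup_t|u(x,t)|$. By \eqref{eq:dom} we have $U\in L^{p_0+1}$ and
\begin{equation}\label{eq:U}
U\lesssim\cK*U^{p_0}.
\end{equation}
Suppose that $U\in L^a$ with $a\ge p_0+1$. By \eqref{eq:adm} and Young's inequality, $U\in L^{\tilde a}$, where $\frac1{\tilde a}=\max\{0,\frac{p_0}a-\frac{1-\vartheta}N\}$. Either $\tilde a=\infty$ or $\frac1a-\frac1{\tilde a}\ge\frac{1-\vartheta}N-\frac1{r_0}>0$. After finitely many steps we arrive at $U\in L^\infty$.

\emph{Step 2: decay.} Now $U^{p_0}\in L^{r_0}$ and $\cK\in L^{r_0'}$, so the right-hand side of \eqref{eq:U} tends to zero at infinity. The weight $e_M(x)\coloneqq\ee^{\min\{|x|,M\}}$ satisfies $e_M(x)\le\ee^{|x-y|}e_M(y)$. Treating a large ball and its complement separately, we obtain
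\[
\|e_MU\|_\infty\le C[\cK]_\infty\|e_MU^{p_0}\|_\infty\le\tfrac12\|e_MU\|_\infty+C'
\]
with $C'$ independent of $M$. Hence $U\le2C'\ee^{-|x|}$.

\emph{Step 3: the equation and the energy space.} The function $u$ contains only odd harmonics. Since $f$ is odd, so does $w\coloneqq\Gamma f(u)\in L^2(\Omega)$. Thus $H_{k^2\omega^2}\hat u_k=\hat w_k$ for all $k$, and $u$ solves \eqref{eq:f}. By \eqref{eq:adm}, for $a\in\{2,\infty\}$ and $k\in\Nodd$,
\begin{equation}\label{eq:gain}
\|\hat u_k\|_a\le\|\cK_k\|_1\|\hat w_k\|_a,\qquad\sum_{k\in\Nodd}k^{2/3}\|\cK_k\|_1<\infty.
\end{equation}
So $w\in H^s(\T;L^2)$ implies $u\in H^{s+2/3}(\T;L^2)$. Since $f$ is Lipschitz on the range of $u$, for $s\le1$ the inclusion $u\in H^s(\T;L^2)$ implies $w\in H^s(\T;L^2)$. Two rounds give $w\in H^1(\T;L^2)$, so $\|\hat w_k\|_2\lesssim k^{-1}$ and $\sum_kk\|\hat u_k\|_2<\infty$. Testing the equation for $\hat u_k$ with $\hat u_k$ yields $\|\nabla\hat u_k\|_2\lesssim k\|\hat u_k\|_2+k^{-1}\|\hat w_k\|_2$, which is summable too. Hence $u\in C(\T;H^1)\cap C^1(\T;L^2)$.
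\end{proof}

\subsection{Small breathers}
In the next proof the constants do not depend on the frequency.

\begin{lemma}\label{lem:small}
Let $f$ satisfy \ref{F}, and suppose that $N\frac{p-1}{p+1}<2-\vartheta$ or $m\notin Z$. Then every half-line $(R,\infty)$ contains a set of positive measure of admissible $\omega$ for which \eqref{eq:f} has a breather with $\|u\|_\infty\le1$.
\end{lemma}

\begin{proof}
Put $r_*\coloneqq\frac{p+1}{p-1}$. By assumption we can choose $r_1\in[q,r_*)$ for which the bound on $[\cK^1]_{r_1}$ in Theorem~\ref{thm:near} is available. Let $\gamma\coloneqq\min\{\frac{r_*}{r_0},\frac{r_*}{r_1}-1\}>0$, and fix $B\ge2$ with $(B-1)\gamma>3N+5$. Take a large $\omega_*$, together with $\varphi$ and $\omega$, as in Theorem~\ref{thm:near}. Of the two intervals we use the one on which $\omega_*^2-\omega^2$ has the sign of $\Gamma$. Let
\[
\eps\coloneqq|\omega_*^2-\omega^2|\approx\rho\,\omega_*=\omega_*^{1-B}.
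\]

We have $H_{\omega^2}\varphi=(\omega_*^2-\omega^2)V\varphi+H_{\omega_*^2}\varphi$, and the last term has norm at most $\rho=o(\eps)$. By \eqref{eq:test}, the function $v_0\coloneqq\eps^{-1}v_{\varphi,1}$ satisfies $\|v_0\|_X\lesssim\|v_0\|_2\lesssim1$ and $J_1(v_0)\gtrsim\eps^{-1}$. Therefore
\[
J(sv_0)\le C(s^q+s^{q_0})-c\,\eps^{-1}s^2\lesssim\eps^{q/(2-q)}=\eps^{r_*}\qquad\text{for all }s\ge0.
\]
Theorem~\ref{thm:crit} and Lemma~\ref{lem:decay} give a breather $u$ with $\int_\Omega uf(u)\lesssim\eps^{r_*}$.

Suppose that $M\coloneqq\|u\|_\infty>1$. Let $(\tilde p,r)$ be $(p_0,r_0)$ or $(p,r_1)$. In both cases $|f(s)|\lesssim|s|^{\tilde p}$ and $0\le\tilde p(r-1)-1\le r$. Thus
\[
|f(u)|^r\lesssim uf(u)\,|u|^{\tilde p(r-1)-1}\le uf(u)M^r,\qquad\text{so that}\qquad\|f(u)\|_r\lesssim\eps^{r_*/r}M.
\]
Now \eqref{eq:dom} and H\"older's inequality yield
\[
M\lesssim[\cK^0]_{r_0}\|f(u)\|_{r_0}+\rho^{-1}[\cK^1]_{r_1}\|f(u)\|_{r_1}\lesssim\omega_*^{3N+5}\eps^\gamma M.
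\]
By the choice of $B$ this is impossible for large $\omega_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Example~\ref{ex:sg}]
For (a), take $f(s)=|s|^{p-1}s$, $p_0=p$ and any admissible $\omega$. The integral in \eqref{eq:test} is positive if $k=1$ and $\varphi$ oscillates rapidly. It is negative if $\varphi\ne0$ is fixed and $k$ is large. So there is $v_0$ with $J_1(v_0)>0$ for either sign of $\Gamma$. The claim follows from Theorems~\ref{thm:adm} and~\ref{thm:crit} and Lemma~\ref{lem:decay}.

For (b) and (c), choose $p_0$ close to $1$ and apply Lemma~\ref{lem:small} to the odd function with $f(s)=\min\{s^p,s^{p_0}\}$ for $s\ge0$. Since $\|u\|_\infty\le1$, the function $u(x,\omega t)$ solves \eqref{eq:main}.

For Example~\ref{ex:sg}, take $m=1$, $\Gamma=1$, $p=3$ and $p_0\le2$ close to $1$. Let $f(s)=s-\sin s$ on $[0,1]$ and $f(s)=f(1)s^{p_0}$ for $s\ge1$. On $[0,1]$ we have $sf'(s)\ge s^3/3\ge2f(s)$. Hence \ref{F} holds and Lemma~\ref{lem:small} applies.
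\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
For $s\ge0$, the functions with $\sum_k(1+|k|)^s\|\hat u_k\|_\infty<\infty$ form an algebra $\mathcal A_s$. We use \eqref{eq:gain} with $w=\Gamma u^p$. It shows that $u\in\mathcal A_0$, and that $u\in\mathcal A_s$ implies $u\in\mathcal A_{s+2/3}$. So $\|\hat u_k\|_\infty$ and $\|\hat w_k\|_\infty$ decay faster than any power of $|k|$. From $\Delta\hat u_k=(m-k^2\omega^2V)\hat u_k-\hat w_k$ we get the same decay for $\|\hat u_k\|_{C^1}$, and hence for a H\"older norm of $\hat w_k$. By Schauder's estimate, $\|\hat u_k\|_{C^2}$ also decays faster than any power.
\end{proof}

\appendix

\section{Details on the examples}\label{sec:media}

In this appendix we prove Theorem~\ref{thm:media}.

\medskip
\noindent\textbf{Scales.} Let $P\ge10$ be an integer, to be chosen in terms of $N$ and $\alpha$. Let $e_0\ge10P$ be a large integer, and put $e_{j+1}\coloneqq\lceil(1+\frac1P)e_j\rceil$. We define
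\[
\delta_j\coloneqq2^{-e_j},\qquad K_j\coloneqq\delta_j^{-P^2},\qquad\ell_j\coloneqq\frac{\delta_j^{-4}}{K_j},\qquad h_j\coloneqq\frac{\delta_j}{K_{j+1}},\qquad n_j\coloneqq\frac{\delta_{j-1}}{\delta_j}.
\]
The $j$-th term of $V$ will have amplitude about $\delta_j$, period $\ell_j$ and step width $h_j$. Its task is to reflect the frequencies between $K_j$ and $K_{j+1}$. All these numbers are powers of two. Since $e_j/P\le e_{j+1}-e_j\le2e_j/P$, we have
\[
\delta_j^2\le\delta_{j+1}\le2^{-10}\delta_j,\qquad\delta_j^{-P}\le K_{j+1}/K_j\le\delta_j^{-2P}.
\]
In particular $h_{j-1}/\ell_{j+1}\ge\delta_j^{9-P}$, and for $j\ge1$
\begin{equation}\label{eq:scales}
4\ell_{j+1}\le h_{j-1}\le\tfrac14\ell_j,\qquad n_jh_j\le\tfrac18h_{j-1},\qquad\ell_{j-1}K_{j+1}\le K_j^{5/P}.
\end{equation}
An \emph{$h$-interval} is an interval $(ih,(i+1)h]$ with $i\in\Z$, and an \emph{$h$-cube} is a product of $N$ of them.

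\medskip
\noindent\textbf{Definition of $V$.} For $j\ge1$ let $F_j$ be the $\ell_j$-periodic function with
\[
F_j(y)\coloneqq\begin{cases}20+\sin(\delta_j^{-3}\log y),&0<y\le\ell_j/2,\\0,&\ell_j/2<y\le\ell_j.\end{cases}
\]
Let $S_j$ be the step function whose value on each $h_j$-interval is the value of $F_j$ at the right endpoint, rounded down to a multiple of $\delta_j$. Likewise, let $S_0$ be the function on $\R^N$ whose value on each $h_0$-cube is the value of $V_*$ at the center, rounded down to a multiple of $\delta_0$.

We remove the jumps by convolution with measures of Cantor type, which keeps the functions locally constant on most of the line. Let $\xi_i$ be independent and uniformly distributed on $\{0,\dots,n_i-1\}$, and let $\pi_j$ be the law of $\sum_{i>j}\xi_ih_i$. By \eqref{eq:scales} it is supported in $[0,h_j/4]$. The function $W_j\coloneqq\pi_j*S_j$ is $\ell_j$-periodic, takes values in $[0,21]$ and vanishes on $[\frac58\ell_j,\ell_j]$. We define
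\begin{equation}\label{eq:V}
V(x)\coloneqq(\pi_0^{\otimes N}*S_0)(x)+\sum_{j\ge1}\delta_j\bigl(W_j(x_1)+\dots+W_j(x_N)\bigr).
\end{equation}
This function is $\Z^N$-periodic and tends uniformly to $V_*$ as $e_0\to\infty$. We fix $e_0$ so large that $\inf V>0$ and $\|V-V_*\|_\infty\le\eps$. Below, $C_N$ denotes constants that depend only on $N$.

\begin{lemma}\label{lem:V}
\begin{enumerate}
\item $V$ is H\"older continuous.
\item Let $j\ge2$, and let $I$ be the last $\ell_j$-interval in some $\ell_{j-1}$-interval. Then for $x=(x_1,x')\in I\times\R^{N-1}$,
\[
V(x)=V^\flat(x')+\delta_jW(x_1),\qquad\text{where }0\le W-W_j\le\tfrac1{32}.
\]
The same holds for the other coordinates.
\item Let $j\ge2$. Up to translation, the number of different restrictions of $V$ to $\ell_j$-cubes is $\lesssim K_j^{C_N/P}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $j<i$. The possible values of $\xi_{j+1}h_{j+1}+\dots+\xi_ih_i$ are multiples of $h_i$, and each has probability $\delta_i/\delta_j$. So $\pi_j$ gives mass at most $2\delta_i/\delta_j$ to an interval of length $h_i$. If $|y-y'|\le h_i$, the points $s\in[0,h_j/4]$ with $S_j(y-s)\ne S_j(y'-s)$ lie in one such interval. Hence $\delta_j|W_j(y)-W_j(y')|\lesssim\delta_i$. The first term of \eqref{eq:V} is treated in the same way, and the terms with $j\ge i$ have total size $\lesssim\delta_i$. For $|x-\tilde x|\le h_i$ we obtain
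\[
|V(x)-V(\tilde x)|\lesssim(i+1)\delta_i\lesssim\delta_i^{1/2}.
\]
Since $h_{i+1}\ge\delta_i^{5P^2}$, this proves (a) with the exponent $1/(10P^2)$.

(b) Let $V_j$ be the part of \eqref{eq:V} with indices at most $j$. For $i<j$, the measure $\pi_i$ is the convolution of $\pi_j$ with a uniform distribution on $\delta_i/\delta_j$ points of $h_j\Z$. Therefore
\begin{equation}\label{eq:Uj}
V_j=\pi_j^{\otimes N}*U_j,
\end{equation}
where $U_j$ is constant on $h_j$-cubes, bounded uniformly in $j$, and has values in $\delta_j^{N+2}\Z$. By \eqref{eq:scales}, $I$ lies in the last quarter of an $h_{j-2}$-interval. So $V_{j-2}$ does not depend on $x_1\in I$. Moreover $W_{j-1}=0$ on $I$. The claim follows with $\delta_jW\coloneqq\sum_{i\ge j}\delta_iW_i$.

(c) The function $V-V_{j-2}$ is $\ell_{j-1}$-periodic in each variable. By \eqref{eq:Uj}, the restriction of $V_{j-2}$ to an $h_{j-2}$-cube is determined by $2^N$ values of $U_{j-2}$. Since $\ell_j\le h_{j-2}\le\ell_{j-1}$, the restriction of $V$ to an $\ell_j$-cube is determined by these values and by the position of the cube modulo $\ell_{j-1}$. The number of possibilities is
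\[
\lesssim\delta_j^{-(N+2)2^N}(\ell_{j-1}/\ell_j)^N\le\delta_j^{-C_NP}=K_j^{C_N/P}.\qedhere
\]
\end{proof}

\medskip
\noindent\textbf{Instability zones.} The next lemma says that in an instability zone every solution is small in the middle, compared with its size on the whole interval.

\begin{lemma}\label{lem:ode}
Let $a,\kappa,L>0$, and let $\psi''+q\psi=0$ on $[-L,L]$, where $q$ is bounded and complex-valued. Assume one of the following conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\kappa^2=a$ and $\re q\le-a$.
\item $\kappa^2\ge16a$ and $|q(y)-\kappa^2-a\sin(2\kappa y+2\theta_0)|\le a/8$ for some $\theta_0\in\R$.
\end{enumerate}
Then $E(t)\coloneqq\int_{-t}^t|\psi|^2+\kappa^{-2}|\psi'|^2\dd y$ satisfies $E(L/2)\le\exp(-\frac{aL}{32\kappa})E(L)$.
\end{lemma}

\begin{proof}
Let $\varrho\coloneqq|\psi|^2+\kappa^{-2}|\psi'|^2$. It suffices to find a function $\Phi$ with $|\Phi|\le2\varrho$ and $\Phi'\ge\frac a{8\kappa}\varrho$, because then $E\le\frac{16\kappa}aE'$. In case (i) we take $\Phi=\kappa^{-1}\re(\psi'\overline\psi)$.

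In case (ii) let $\theta\coloneqq\kappa y+\theta_0$, and write
\[
\psi=A_1\cos\theta+A_2\sin\theta,\qquad\psi'=\kappa(-A_1\sin\theta+A_2\cos\theta).
\]
Then $\varrho=|A_1|^2+|A_2|^2$ and $(A_1',A_2')=\kappa^{-1}(q-\kappa^2)\,\psi\,(\sin\theta,-\cos\theta)$. Consequently,
\[
(|A_1|^2-|A_2|^2)'\ge\frac a\kappa\Bigl(\frac\varrho2-\frac\varrho2\cos4\theta+2\re(A_1\overline{A_2})\sin2\theta\Bigr)-\frac a{4\kappa}\varrho.
\]
We take
\[
\Phi\coloneqq|A_1|^2-|A_2|^2+\frac a{\kappa^2}\Bigl(\frac\varrho8\sin4\theta+\re(A_1\overline{A_2})\cos2\theta\Bigr).
\]
The derivatives of $\sin4\theta$ and $\cos2\theta$ cancel the two oscillating terms. We also have $|\varrho'|\le\frac{9a}{4\kappa}\varrho$ and $|(A_1\overline{A_2})'|\le\frac{9a}{8\kappa}\varrho$. Hence $\Phi'\ge\frac a\kappa\varrho\,(\frac14-\frac1{16}\cdot\frac{45}{32})\ge\frac a{8\kappa}\varrho$.
\end{proof}

We now show that the slabs from Lemma~\ref{lem:V}(b) are almost opaque. Put $\eta_j\coloneqq\exp(-\delta_j^{-1/4})$. This tends to zero faster than any power of $1/K_{j+1}$.

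\begin{lemma}\label{lem:wall}
Let $m\ge0$, let $j$ be sufficiently large, and put $\ell\coloneqq\ell_{j-1}$. Let $\lambda\in[K_j^2,K_{j+1}^2]$, and let $z\in\mathbb C$, $|z|\le1$, be such that $R\coloneqq(H_\lambda-z)^{-1}$ exists and $\|R\|_{L^2\to L^2}\le\eta_j^{-1}$. If $n\in\Z$ and $\phi\in L^2(\R^N)$ vanishes on $\{x_1>n\ell\}$, then
\[
\|R\phi\|_{H^1(\{x_1>(n+i)\ell\})}\le\eta_j^i\|\phi\|_2\qquad\text{for all integers }i\ge1.
\]
The same holds in the opposite direction and for the other coordinates.
\end{lemma}

\begin{proof}
Testing the equation shows that $\|R\|_{L^2\to H^1}\le\eta_j^{-2}$. It therefore suffices to prove that every $u\in H^2(\R^N)$ with $(H_\lambda-z)u=0$ on $\{x_1>n\ell\}$ satisfies
\begin{equation}\label{eq:step}
\|u\|_{H^1(\{x_1>(n+1)\ell\})}\le\eta_j^3\|u\|_{H^1(\{x_1>n\ell\})}.
\end{equation}

\emph{Step 1: separation of variables.} Let $I$ be the last $\ell_j$-interval in $(n\ell,(n+1)\ell]$. We identify it with $(0,\ell_j]$ and call the variable $y$. Put $a\coloneqq\delta_j\lambda$, which tends to infinity with $j$. By Lemma~\ref{lem:V}(b), on the slab $I\times\R^{N-1}$ we have
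\[
H_\lambda=-\partial_y^2-aW(y)-T,\qquad T\coloneqq\Delta_{x'}-m+\lambda V^\flat(x')\le\lambda\|V\|_\infty.
\]
By the spectral theorem we may regard $T$ as multiplication by a real function $\mu\le\lambda\|V\|_\infty$ on some measure space, which is a point if $N=1$. For almost every point of this space, the corresponding component $\psi\in H^2(I)$ of $u$ solves
\[
\psi''+q\psi=0,\qquad q\coloneqq\mu+z+aW.
\]

\emph{Step 2: every $\mu$ meets an instability zone.} We choose an interval $[y_\mu-L_\mu,y_\mu+L_\mu]\subset I$ on which Lemma~\ref{lem:ode} applies.

If $\mu\le-2a$, let $\kappa^2\coloneqq a$, $y_\mu\coloneqq\frac34\ell_j$ and $L_\mu\coloneqq\frac18\ell_j$. Since $W\le\frac1{32}$ on this interval, condition (i) holds. Moreover $aL_\mu/\kappa\ge\delta_j^{-3}$.

If $\mu>-2a$, let
\[
\kappa^2\coloneqq\mu+20a,\qquad y_\mu\coloneqq\frac{\delta_j^{-3}}{2\kappa},\qquad L_\mu\coloneqq\frac{\delta_j^{3/2}}8y_\mu.
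\]
Then $18a\le\kappa^2\lesssim\lambda$, so that $y_\mu\le\ell_j/8$ and $\kappa h_j\lesssim\delta_j$. For $|y-y_\mu|\le L_\mu$ we have
\[
\bigl|\delta_j^{-3}\log y-\delta_j^{-3}\log y_\mu-2\kappa(y-y_\mu)\bigr|\le\delta_j^{-3}(L_\mu/y_\mu)^2=\tfrac1{64}.
\]
Since $|F_j'|\le4\kappa$ on $[y_\mu/2,2y_\mu]$, for the same $y$ we also have
\[
|W_j(y)-F_j(y)|\le8\kappa h_j+\delta_j\lesssim\delta_j.
\]
Together with $|W-W_j|\le\frac1{32}$ and $|z|\le1$, this gives condition (ii). Here $aL_\mu/\kappa=\delta_j^{-1/2}\lambda/(16\kappa^2)$.

In both cases we have
\[
aL_\mu/\kappa\gtrsim\delta_j^{-1/2},\qquad L_\mu\ge1/K_{j+1},\qquad1\le\kappa\lesssim K_{j+1}.
\]

\emph{Step 3: cutting.} Fix a smooth function $\chi$ which equals $0$ on $(-\infty,-\frac12]$ and $1$ on $[\frac12,\infty)$, and let $\chi_\mu(y)\coloneqq\chi((y-y_\mu)/L_\mu)$. Define $w$ to be $0$ to the left of the slab and $u$ to the right of it. Inside the slab, let $w$ have the components $\chi_\mu\psi$.

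The cutoff is a Borel function of $T$, and it is bounded together with its derivatives in $y$. Hence $w$ belongs to $H^2(\R;L^2)\cap L^2(\R;H^2)=H^2(\R^N)$. The function $(H_\lambda-z)w$ vanishes outside the slab, and inside it has the components $-2\chi_\mu'\psi'-\chi_\mu''\psi$. By Lemma~\ref{lem:ode},
\[
\|2\chi_\mu'\psi'+\chi_\mu''\psi\|_{L^2(I)}^2\le CK_{j+1}^4\exp(-c\,\delta_j^{-1/2})\|\psi\|_{H^1(I)}^2\le\eta_j^{10}\|\psi\|_{H^1(I)}^2.
\]
We integrate over the components and apply $R$. This gives $\|w\|_{H^1}\le\eta_j^3\|u\|_{H^1(I\times\R^{N-1})}$, which implies \eqref{eq:step}. For the opposite direction we use $1-\chi$ in place of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:media}]
It remains to verify \ref{A2}--\ref{A4}. For a cube $Q$ let $3Q$ and $5Q$ denote the concentric dilates.

\emph{Assumption \ref{A2}.} For $j\ge3$ consider the Dirichlet problems
\begin{equation}\label{eq:box}
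(-\Delta+m)\varphi=\nu V\varphi\quad\text{on }5Q,\qquad Q\text{ an }\ell_{j-1}\text{-cube}.
\end{equation}
By Lemma~\ref{lem:V}(c), the number of different problems up to translation is $\lesssim K_j^{C_N/P}$. Their ordered eigenvalues are functions $\nu(m)$. By the min-max principle, the difference quotients of these functions lie between $1/\max V$ and $1/\min V$.

We keep the functions with $\frac12K_j^2\le\nu(0)\le2K_{j+1}^2$. By comparison with the Dirichlet Laplacian and \eqref{eq:scales}, each problem contributes $\lesssim(\ell_{j-1}K_{j+1})^N\le K_j^{5N/P}$ of them. Let $(\nu_n)$ be the list of all these functions, for all $j\ge3$, ordered by their values at $m=0$. Then
\[
n\lesssim\sum_{j\,:\,K_j^2\le2\nu_n(0)}K_j^{C_N/P}\lesssim\nu_n(0)^{C_N/(2P)}.
\]
So \ref{A2} holds if we choose $P\ge\max\{C_N,6\}/\alpha$.

\emph{Assumption \ref{A3}.} Let $\lambda\in\sigma_m\cap[K_j^2,K_{j+1}^2]$ with $j$ large, and write $\eta=\eta_j$, $\ell=\ell_{j-1}$. Since $H_\lambda$ is self-adjoint and not invertible, $R\coloneqq(H_\lambda-\ii\eta)^{-1}$ has norm exactly $\eta^{-1}$. With $Q$ running over all $\ell$-cubes, we decompose
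\[
R=\sum_{n\in\Z^N}\sum_Q\one_{Q+n\ell}\,R\,\one_Q.
\]
The inner sum has norm $\sup_Q\|\one_{Q+n\ell}R\one_Q\|$. By Lemma~\ref{lem:wall}, this is at most $\eta^{|n|_\infty-1}$ when $|n|_\infty\ge2$. Therefore $\eta^{-1}\le3^N\sup_Q\|R\one_Q\|+1$. So there are a cube $Q$ and a function $\phi$ supported in $Q$, with $\|\phi\|_2=1$, such that $u\coloneqq R\phi$ satisfies $\|u\|_2\gtrsim\eta^{-1}$. Lemma~\ref{lem:wall} also gives $\|u\|_{H^1(\R^N\setminus3Q)}\lesssim\eta$.

Let $\zeta$ be a standard cutoff function which equals $1$ on $3Q$ and is supported in the interior of $5Q$. Then $\|\zeta u\|_2\gtrsim\eta^{-1}$, while
\[
\|H_\lambda(\zeta u)\|_2=\|\phi+\ii\eta\zeta u-2\nabla\zeta\cdot\nabla u-u\Delta\zeta\|_2\le2+C\ell^{-2}\eta\le3.
\]
Normalizing the real or the imaginary part of $\zeta u$, we obtain a real $\varphi$ with $\|\varphi\|_2=1$ and $\|H_\lambda\varphi\|_2\lesssim\eta$. Since $\varphi$ is supported in the interior of $5Q$, problem \eqref{eq:box} has an eigenvalue with $|\nu(m)-\lambda|\lesssim\eta$. For large $j$ this function $\nu$ is on our list. This proves \ref{A3}, and it shows that the list is infinite.

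\emph{Assumption \ref{A4}.} Let $\lambda\in[K_j^2,K_{j+1}^2]$ with $j$ large and $D\ge\lambda^{-b}$. Then $D\le\lambda$ and $\|H_\lambda^{-1}\|\le CD^{-1}\le\eta_j^{-1}$. Let $Q,Q'$ be two cubes. In some coordinate they are separated by $i$ full $\ell_{j-1}$-intervals, where
\[
i\ge\frac{\dist(Q,Q')}{\sqrt N\,\ell_{j-1}}-2\ge\lambda^{(1-\alpha)/2}\dist(Q,Q')-2.
\]
Here we used \eqref{eq:scales} and $P\ge6/\alpha$. If $i=0$, the bound on $\|H_\lambda^{-1}\|$ is enough. If $i\ge1$, Lemma~\ref{lem:wall} with $z=0$ gives $\|\one_QH_\lambda^{-1}\one_{Q'}\|\le\eta_j^i\le D^{-1}\ee^{-i}$.
\end{proof}

\section{Proofs of kernel estimates}\label{sec:kernel}

In this appendix we prove Theorems~\ref{thm:adm} and~\ref{thm:near}. We first turn \ref{A4} into a pointwise bound.

\begin{lemma}\label{lem:green}
In the situation of \ref{A4}, the operator $H_\lambda^{-1}$ has an integral kernel whose modulus is at most $(\mathcal G_\lambda+D^{-1}\mathcal E_\lambda)(x-y)$, where
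\[
[\mathcal G_\lambda]_r\lesssim\lambda^{\frac N{2r}-1}\quad\text{for }r>N,\qquad[\mathcal E_\lambda]_r\lesssim\lambda^{\frac N{2r}+\frac{N\alpha}2}\quad\text{for }r\ge1.
\]
\end{lemma}

\begin{proof}
Let $A\coloneqq(-\Delta+\lambda)^{-1}$ and $Y\coloneqq\lambda(V+1)-m$, so that $H_\lambda=A^{-1}-Y$ and $|Y|\lesssim\lambda$. Iterating the resolvent identity on both sides gives
\[
H_\lambda^{-1}=\sum_{i=0}^{2N-1}(AY)^iA+(AY)^NH_\lambda^{-1}(YA)^N.
\]
Let $\beta_i$ be the convolution kernel of $(1-\Delta)^{-i}$. It satisfies $0\le\beta_i(x)\lesssim|x|^{1-N}\ee^{-3|x|/4}$, and $\beta_N(x)\lesssim\ee^{-|x|/2}$. The kernel of the finite sum is bounded by
\[
\mathcal G_\lambda(x-y)\coloneqq C\lambda^{\frac N2-1}\sum_{i=1}^{2N}\beta_i\bigl(\sqrt\lambda\,(x-y)\bigr).
\]

The kernel $k_x(y)$ of $(AY)^N$ satisfies $|k_x(y)|\lesssim\lambda^{N/2}\ee^{-\sqrt\lambda|x-y|/2}$. The last term has the kernel $\langle k_x,H_\lambda^{-1}k_y\rangle_{L^2}$. We decompose $\R^N$ into cubes of side $\lambda^{-1/2}$ and use \ref{A4}. Up to a constant, this bounds the kernel by
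\[
\frac{\lambda^{N/2}}D\sum_{Q,Q'}\exp\Bigl(-\tfrac{\sqrt\lambda}2\dist(x,Q)-\lambda^{\frac{1-\alpha}2}\dist(Q,Q')-\tfrac{\sqrt\lambda}2\dist(Q',y)\Bigr).
\]
For large $\lambda$, the triangle inequality shows that we can take
\[
\mathcal E_\lambda(x)\coloneqq C\lambda^{N/2}\exp(-\lambda^{(1-\alpha)/2}|x|).
\]
Both norm estimates follow by scaling.
\end{proof}

Let $s_n\coloneqq\sqrt{\nu_n(m)}$, so that $n\lesssim s_n^\alpha$ by \ref{A2}. For $\omega\ge2$, let $k_n\in\Nodd$ minimize $|k\omega-s_n|$, and put
\[
d_n\coloneqq|k_n\omega-s_n|\le\omega.
\]
For every other $k\in\Nodd$ we have $|k\omega-s_n|\ge|k-k_n|$. The hypothesis of the next lemma is our version of the gap condition (A7) of \cite{H}.

\begin{lemma}\label{lem:div}
Let $m\ge0$ and $b_0>0$. If $\omega$ is sufficiently large and $d_n\ge\omega^{-b_0}n^{-4}$ for all $n$, then $\omega$ is admissible. Moreover,
\begin{equation}\label{eq:split}
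\cK\le\cK^*+\sum_{n\in\N}\frac{\mathcal F_n}{d_n},
\end{equation}
where $[\cK^*]_r\lesssim1$ if $\frac Nr\le1-\vartheta$, and
\begin{equation}\label{eq:Fn}
[\mathcal F_n]_r\lesssim\omega^\tau s_n^{\tau-1}\qquad\text{for all }r\ge1,\text{ with }\tau\coloneqq\tfrac Nr+N\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=k^2\omega^2$ with $k\in\Nodd$, and let $\tilde D\coloneqq\inf_n|\lambda-s_n^2|\le\lambda$. If $s_n^2\le2\lambda$, then $n\le\lambda$ and $|\lambda-s_n^2|\ge d_n$. Hence $\tilde D\ge\lambda^{-b_0-4}$. By \ref{A3} with $b=b_0+5$, every point of $\sigma_m\cap[\lambda/2,\infty)$ lies within $\tilde D/2$ of some $s_n^2$. It follows that $D\ge\tilde D/2\ge\lambda^{-b}$. By Lemma~\ref{lem:green} we can take
\[
\cK_k\coloneqq\mathcal G_{k^2\omega^2}+\sum_{n\in\N}\frac{2\,\mathcal E_{k^2\omega^2}}{|k\omega-s_n|\,(k\omega+s_n)}.
\]
Let $\cK^*$ collect the terms $\mathcal G_{k^2\omega^2}$ and the terms with $k\ne k_n$, and put $\mathcal F_n\coloneqq4s_n^{-1}\mathcal E_{k_n^2\omega^2}$. This gives \eqref{eq:split}. Since $k_n\omega\le2\omega s_n$, it also gives \eqref{eq:Fn}.

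Now let $s\ge0$ and $s+\frac Nr\le1-\vartheta$, that is, $s+\tau\le1-6\alpha$. We estimate the three kinds of terms in the sum \eqref{eq:adm}. The terms $\mathcal G_{k^2\omega^2}$ contribute $\lesssim\sum_kk^{-1-\vartheta}\lesssim1$. The terms with $k\ne k_n$ contribute
\[
\lesssim\sum_n\sum_{k\ne k_n}\frac{(k\omega+s_n)^{-6\alpha}}{|k\omega-s_n|}\le\sum_ns_n^{-3\alpha}\sum_{k\ne k_n}|k-k_n|^{-1-3\alpha}\lesssim1.
\]
The terms with $k=k_n$ contribute $\lesssim\omega\sum_ns_n^{-6\alpha}d_n^{-1}\lesssim\omega^{1+b_0}\sum_nn^{-2}<\infty$.
\end{proof}

To select frequencies we use an elementary estimate. Let $R\ge2$, $s\ge1$ and $0<\eps\le1$, and let $I\subset[R,2R]$ be an interval. Then
\begin{equation}\label{eq:meas}
\bigl|\{\omega\in I:\dist(s,\omega\N)<\eps\}\bigr|\lesssim\eps\Bigl(\frac Rs+\frac{|I|}R\Bigr),
\end{equation}
and the set is empty if $s<R/2$. Indeed, at most $3+s|I|/R^2$ positive integers $k$ satisfy $|k\omega-s|<\eps$ for some $\omega\in I$. Each of them has $k\ge s/(4R)$ and contributes an interval of length at most $2\eps/k$.

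\begin{proof}[Proof of Theorem~\ref{thm:adm}]
By \eqref{eq:meas}, the set of $\omega\in[R,2R]$ with $d_n<\omega^{-1}n^{-4}$ for some $n$ has measure $\lesssim R^{-1}$. We sum over dyadic $R$ and apply Lemma~\ref{lem:div} with $b_0=1$.
\end{proof}

The next lemma defines the null set $Z$.

\begin{lemma}\label{lem:Z}
For every $m\ge0$ outside a null set $Z$ and all sufficiently large $l$,
\begin{equation}\label{eq:Z}
\dist(s_n,s_l\N)\ge s_l^{-2}n^{-2}\qquad\text{for all }n\text{ with }s_n\ge s_l^2.
\end{equation}
\end{lemma}

\begin{proof}
We restrict $m$ to a bounded interval, on which the constants may depend, and put $\bar s_n\coloneqq\sqrt{\nu_n(0)}$. By \ref{A2} we have $s_n(m)\approx\bar s_n$, and the difference quotients of $m\mapsto s_n(m)$ are $\approx1/\bar s_n$.

Let $l$ be large. Suppose that $s_n\ge s_l^2$ and $|ks_l-s_n|<s_l^{-2}n^{-2}$ for some $m$. Then $\bar s_n\gtrsim\bar s_l^2$ and $k\approx\bar s_n/\bar s_l$. So the difference quotients of $m\mapsto ks_l(m)-s_n(m)$ are $\gtrsim k/\bar s_l$, and the set of such $m$ has measure $\lesssim\bar s_l^{-1}n^{-2}k^{-1}$. Summing over $k\approx\bar s_n/\bar s_l$ and over $n$, we see that \eqref{eq:Z} fails on a set of measure $\lesssim\bar s_l^{-1}$. This is summable in $l$, so the Borel--Cantelli lemma applies.
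\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
The set $\sigma_m$ is unbounded. We apply \ref{A3} with $b=B$ to a large $\lambda\in\sigma_m$, and obtain an index $l$ and a function $\varphi$. Let $\omega_*\coloneqq s_l$. Then $\|H_{\omega_*^2}\varphi\|_2\lesssim\lambda^{-B}\approx\rho^2$, which proves (a).

Let $I$ be one of the intervals $\omega_*\pm[\rho,2\rho]$. We use \eqref{eq:meas} with $R=\frac23\omega_*$ and sum over $n$. If $c_0>0$ is a small absolute constant, the set of $\omega\in I$ with
\begin{equation}\label{eq:dn}
d_n\ge c_0n^{-2}\min\{1,\rho s_n/\omega_*\}\qquad\text{for all }n
\end{equation}
has measure at least $\rho/2$. These frequencies are admissible by Lemma~\ref{lem:div} with $b_0=B+2$. By \eqref{eq:split} and \eqref{eq:dn} we have $\cK\le\cK^0+\rho^{-1}\cK^1$, where
\[
\cK^0\coloneqq\cK^*+C\sum_nn^2\mathcal F_n,\qquad\cK^1\coloneqq C\omega_*\sum_nn^2s_n^{-1}\mathcal F_n.
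\]
Now we use \eqref{eq:Fn} and $s_n^{-6\alpha}\lesssim n^{-6}$. We find $[\cK^0]_r\lesssim\omega_*$ if $\tau\le1-6\alpha$, and $[\cK^1]_r\lesssim\omega_*^3$ if $\tau\le2-6\alpha$. These are the two ranges of $r$ in (b).

Finally let $m\notin Z$. If $s_n\ge\omega_*^2$, then $|k_n\omega-k_n\omega_*|\le8\rho s_n/\omega_*$, so \eqref{eq:Z} gives
\[
\omega_*^{-2}n^{-2}\le d_n+8\rho s_n/\omega_*.
\]
Together with \eqref{eq:dn} this yields $d_n\gtrsim\omega_*^{-2}n^{-4}$. For these $n$ we put the whole term $\mathcal F_n/d_n$ into $\cK^0$, after which $[\cK^0]_r\lesssim\omega_*^3$ for $\tau\le1-6\alpha$. Only the terms with $s_n<\omega_*^2$ remain in $\cK^1$. For every $r\ge1$ we have $\tau\le N+1$, and therefore
\[
[\cK^1]_r\lesssim\omega_*^{1+3\tau}\sum_nn^2s_n^{-2}\lesssim\omega_*^{3N+4}.\qedhere
\]
\end{proof}

\end{document}
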